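\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\calH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Homogenization for the Thermo-Diffusive System]{Homogenization for the Thermo-Diffusive System in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove stochastic homogenization for the thermo-diffusive model of combustion, in which heat and fuel diffuse at different rates. The result holds for ignition reactions with finite ranges of dependence, in dimensions $d\le 3$, and for Lewis numbers greater than but close to $1$. Flames have deterministic speeds in all directions, and their large scale motion is governed by a Hamilton-Jacobi equation. We also obtain Wulff shapes in all stationary ergodic media. Such results were known for Lewis number $1$, when the model reduces to a scalar equation. The system is not cooperative, and our main tool is a new comparison principle that holds inside and ahead of the flame.
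\end{abstract}
\maketitle

\section{Introduction}

The thermo-diffusive system
\begin{equation}\label{1.1}
u_t=L\Delta u+Yg(x,u,\omega),\qquad Y_t=\Delta Y-Yg(x,u,\omega),
\end{equation}
posed on $(0,\infty)\times\R^d$, is the basic model of a premixed flame. Here $u$ is the temperature, $Y$ is the fraction of fuel, the \emph{Lewis number} $L$ is the ratio of their diffusivities, and $\omega\in\Omega$ is a sample of a random medium. The rate $g$ increases with $u$ and vanishes at low temperatures. A flame is a moving layer between the burnt state $(u,Y)=(1,0)$ and the fresh state $(0,1)$. To follow it over long distances, one lets
\begin{equation}\label{1.2}
(u_\eps,Y_\eps)(t,x):=(u,Y)(t/\eps,x/\eps).
\end{equation}
\emph{Homogenization} means that as $\eps\to0$, the layer becomes an interface whose velocity is a deterministic function $c^*(e)$ of its normal $e$.

If $L=1$ and $u+Y=1$ initially, then \eqref{1.1} reduces to the scalar equation $u_t=\Delta u+(1-u)g(x,u,\omega)$, for which this question is well understood. Nolen and Ryzhik \cite{NR} treated $d=1$. Zlato\v s \cite{Z} proved that flames have bounded widths when $d\le3$, and that this can fail when $d\ge4$. Lin and Zlato\v s \cite{LZ} used this to obtain Wulff shapes in stationary ergodic media and homogenization in isotropic ones. Zhang and Zlato\v s \cite{ZZ,ZZ2} then proved homogenization, later with rates, for reactions with finite ranges of dependence. All these works rest on the comparison principle.

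That principle is lost when $L\neq1$, because more heat promotes the reaction but also depletes the fuel. The loss is not merely technical, as flames can become cellular for $L<1$ and pulsating for $L>1$ \cite{MS,S}. Accordingly, much less is known. Planar traveling waves exist \cite{BNS}, waves in two dimensions have been constructed for $L$ near $1$ \cite{DM}, and pulsating waves are known in a one-dimensional model of sprays \cite{CDRR}. KPP-type systems can be studied through their linearizations (see, e.g., \cite{BHKR}), but ignition reactions cannot. For the Cauchy problem, even a uniform bound on the temperature is a recent result \cite{CX,LRR,W}. We know of no theorem that identifies the asymptotic speeds of ignition flames with $L\ne1$ in general periodic or random media in dimensions $d\ge2$.

In this paper we prove homogenization for \eqref{1.1} when $L>1$ is close to $1$. The medium need not be close to a homogeneous one. Our method does not cover $L<1$ or large $L$.

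The proof begins with the observation that a weak form of the comparison principle survives. Burning a small amount of fuel releases heat, but it also removes fuel that would have burnt later. We show that when $L>1$ is close to $1$, the net effect on the temperature can be negative only in gas that burnt long ago. Little fuel is left there, so the negative effect can be absorbed. This yields Theorem \ref{T.comp} below, which needs one of the two compared solutions to have a flame of bounded width. We prove the width bound together with monotonicity in time, and then show that flames forget their past up to logarithmic errors. At that point we can use the martingale method of Kesten \cite{Ke}, in the form developed for fronts by Armstrong, Cardaliaguet, and Souganidis \cite{AC,ACS} and by Zhang and Zlato\v s \cite{ZZ}.

\subsection{Hypotheses and Main Results}
Fix $M\ge1$ and $\theta\in(0,\frac12)$, and let $B_r(A):=\bigcup_{x\in A}B_r(x)$.

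\smallskip
\begin{itemize}
\item[\textbf{(H1)}] $g$ is measurable, takes values in $[0,M]$, and is $C^{1,1}$ in $u\ge0$ with $0\le g_u\le M$ and $|g_{uu}|\le M$. Moreover, $g=0$ for $u\le\theta$, and $g\ge\frac1M$ for $u\ge1-\theta$.
\smallskip
\item[\textbf{(H2)}] $g$ is continuous in $x$, and its law is invariant under translations by $\Z^d$.
\smallskip
\item[\textbf{(H3)}] There is $r_0<\infty$ such that $\mathcal E(U)$ and $\mathcal E(U')$ are independent whenever $d(U,U')\ge r_0$. Here $\mathcal E(U)$ is the $\sigma$-algebra generated by $\{g(x,u,\cdot)\,|\,x\in U,\ u\ge0\}$.
\end{itemize}
\smallskip

These hypotheses allow Arrhenius rates with a smooth ignition cutoff, as well as random ignition temperatures. They include periodic and homogeneous media.

We describe the limiting interface by its arrival time. Given a continuous $c^*:\mathbb S^{d-1}\to(0,\infty)$ and a non-empty open $A\subseteq\R^d$, consider
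\begin{equation}\label{1.3}
c^*\Big(\frac{\nabla V}{|\nabla V|}\Big)|\nabla V|=1\quad\text{on }\R^d\setminus\bar A,\qquad V=0\quad\text{on }\bar A.
\end{equation}
This problem has at most one non-negative Lipschitz viscosity solution. Indeed, if $F(\nabla V)$ is the left-hand side, then $v=1-e^{-V}$ is a bounded Lipschitz solution to $v+F(\nabla v)=1$, and such solutions are determined by their boundary values \cite{CL}.

\begin{theorem}\label{T.hom}
For $d\le3$ there is $L_0=L_0(d,M,\theta)>1$ such that if $L\in(1,L_0]$ and $g$ satisfies \textbf{(H1)--(H3)}, then there is a deterministic Lipschitz $c^*:\mathbb S^{d-1}\to(0,\infty)$ for which the following holds almost surely. Let $A\subseteq\R^d$ be non-empty and open, let $0<r_\eps\to0$, and let $(u_\eps,Y_\eps)$ be solutions rescaled as in \eqref{1.2} that satisfy
\[
(1-\tfrac\theta4)\chi_{\{x\,|\,B_{r_\eps}(x)\subseteq A\}}\le u_\eps(0,\cdot)=1-Y_\eps(0,\cdot)\le\chi_{B_{r_\eps}(A)}.
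\]
Then \eqref{1.3} has a non-negative Lipschitz viscosity solution $V$, and
\[
\lim_{\eps\to0}u_\eps=\lim_{\eps\to0}(1-Y_\eps)=\chi_{\{t>V(x)\}}
\]
locally uniformly on $\{(t,x)\,|\,t>0\text{ and }t\ne V(x)\}$.
\end{theorem}

For planar flames we also obtain an error estimate (Proposition \ref{P.speed}). For compactly supported data, ergodicity can replace \textbf{(H3)}.

\begin{theorem}\label{T.wulff}
Let $d\le3$ and $L\in(1,L_0]$, and let $g$ satisfy \textbf{(H1)}, \textbf{(H2)} and be ergodic under translations by $\Z^d$. There are $R_0=R_0(d,M,\theta)$ and a deterministic bounded open convex set $\mathcal S\ni0$ such that the following holds almost surely. If $u(0,\cdot)=1-Y(0,\cdot)\in[0,1]$ has compact support and is at least $1-\frac\theta4$ on some ball of radius $R_0$, then $u(t,tx)$ and $1-Y(t,tx)$ converge to $\chi_{\mathcal S}(x)$ as $t\to\infty$, locally uniformly on $\R^d\setminus\partial\mathcal S$.
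\end{theorem}

\subsection{A Comparison Principle}
The next result is deterministic and holds in all dimensions. By a \emph{rate} we mean a measurable function $g(t,x,u)\in[0,M]$ that is non-decreasing and $M$-Lipschitz in $u$. All solutions are mild solutions with bounded initial data satisfying $u\ge0$ and $0\le Y\le1$. They are unique and global, and these two inequalities persist.

\begin{definition}\label{D.reg}
Let $\Lambda\ge1$. A solution to \eqref{1.1} with rate $g$ is \emph{$\Lambda$-regular} on $[0,t_*)$ if there is a $\Lambda$-Lipschitz $\tau:\R^d\to[0,\infty)$ such that for all $t<t_*$ we have
\[
g(t,x,u(t,x))=0\ \text{ if }t<\tau(x),\qquad\text{and}\qquad Y(t,x)\le\Lambda e^{-(t-\tau(x))/\Lambda}.
\]
\end{definition}

\begin{theorem}\label{T.comp}
There is $L_1=L_1(d,M,\Lambda)>1$ such that the following holds for $L\in[1,L_1]$. Let $(u_i,Y_i)$, $i=1,2$, be solutions with rates $g_1\ge g_2$, one of which is $\Lambda$-regular on $[0,t_*)$ with some $\tau$. If
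\[
u_1\ge u_2\qquad\text{and}\qquad u_1+Y_1\ge u_2+Y_2\qquad\text{at }t=0,
\]
then $u_1(t,x)\ge u_2(t,x)$ whenever $t<t_*$ and $t\le\tau(x)+\Lambda$.
\end{theorem}

\noindent\emph{Remark.} Regularity persists when $\Lambda$ is increased. So the conclusion extends any fixed time past the passage of the flame, provided $L$ is close enough to $1$.

\subsection{Organization of the Paper}
Section \ref{S2} fixes notation and states two elementary estimates. We prove Theorem \ref{T.comp} in Section \ref{S3}, and show in Section \ref{S4} that flames started by sparks are regular when $d\le3$. In Section \ref{S5} we show that they can be restarted at any time. We construct the flame speeds in Section \ref{S6}, and prove Theorems \ref{T.hom} and \ref{T.wulff} in Section \ref{S7}. The proofs of three lemmas are in the appendices.

\section{Preliminaries and Notation}\label{S2}

We write $\kappa:=L-1$, $Z:=1-Y$, and $w:=Yg(t,x,u)$, and we always assume $1\le L\le2$. Constants $c,C>0$ may change from line to line. In Section \ref{S3} they depend on $d,M,\Lambda$. Here and in Section \ref{S4} they depend on $d,M,\theta$, and from Section \ref{S5} on also on $L$ and $r_0$.

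Let $G(t,x):=(4\pi Lt)^{-d/2}e^{-|x|^2/4Lt}$, and let $G_1$ be the same function with $L=1$. Then
\begin{equation}\label{2.1}
G_1\le L^{d/2}G\qquad\text{and}\qquad G\le G_1+\kappa\frac{|x|^2}tG.
\end{equation}
We write $z=(t,x)$ and identify kernels with operators, so that $(Gf)(z)=\int_{0\le t'<t}G(z-z')f(dz')$. They act on \emph{sources} $f=f_1+f_0\delta_0$, where $f_1(t,x)$ and $f_0(x)$ are bounded on bounded time intervals and $\delta_0$ is the Dirac mass at $t=0$. If a kernel $Q$ is bounded by a multiple of $G$ on each bounded time interval, then $I-Q$ can be inverted by its Neumann series, and the inverse preserves non-negativity if $Q\ge0$. We also recall that
\begin{equation}\label{2.2}
G(fG)(\sigma,y)=G(\sigma,y)\,\mathbf E\int_0^\sigma f(s,X_s)\,ds,\qquad X_s=\frac s\sigma y+\beta_s,
\end{equation}
where $\beta$ is a Brownian bridge from $0$ to $0$ on $[0,\sigma]$, whose coordinates have variance at most $4s$ at time $s$. The same holds for $G_1$.

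Outside Section \ref{S3} we also assume $L^{d/2}(1-\frac\theta2)\le1$. We call a solution \emph{adiabatic} if $u+Y=1$ at $t=0$ and its rate is at least $\frac1M$ for $u\ge1-\theta$. In this case $u=Gf$ and $Z=G_1f$ with the same $f=u(0,\cdot)\delta_0+w\ge0$, so
\begin{equation}\label{2.3}
(1-\tfrac\theta2)Z\le u\le1+Mt.
\end{equation}

\begin{lemma}\label{L.hot}
There are $R_0\ge1$, $R_1>R_0+\sqrt d$, and $C_0\ge1$ such that for each adiabatic solution, the function
\[
H(y):=\inf\{t\ge0\,|\,Y(t,\cdot)\le\tfrac\theta4\text{ on }B_{R_0}(y)\}
\]
has the following properties.

(i) $Y(t,x)\le Ce^{C|x-y|-c(t-H(y))}$. Hence $H(x)\le H(y)+C_0(1+|x-y|)$, and $u(t,x)\ge1-\theta$ for $t\ge H(x)+C$.

(ii) If $g(t,x,u(t,x))\ge\frac1{2M}$ on $[s,s+R_1]\times B_{R_1}(y)$, then $H(y)\le s+R_1$.
\end{lemma}

\begin{lemma}\label{L.fs}
Consider two solutions whose rates coincide for $x\notin D$. If $|u_1-u_2|+|Y_1-Y_2|\le\eta+\eta'\chi_D$ at $t=0$, with $\eta\ge0$ and $\eta'\ge1$, then
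\[
|u_1-u_2|+|Y_1-Y_2|\le Ce^{Ct}\big(\eta+\eta'e^{-d(x,D)}\big).
\]
\end{lemma}

Both lemmas are proved in Appendix A.

\section{Proof of the Comparison Principle}\label{S3}

Fix a $\Lambda$-Lipschitz $\tau\ge0$, and let $\alpha(t,x):=(t-\tau(x))_+$ be the \emph{age} of the point $(t,x)$. Consider measurable functions $a,b$ such that
\begin{equation}\label{3.1}
0\le b\le M\chi_{\{t\ge\tau(x)\}}\qquad\text{and}\qquad0\le a\le M\Lambda e^{-\alpha/\Lambda}.
\end{equation}
Let $G_b$ be the Green's function of $\partial_t-\Delta+b$, so that $0\le G_b\le G_1$, and let
\[
K:=G-GbG_b.
\]
This is the response of the temperature to the burning of fuel. That is, if $\phi=Gr$ and $\psi=G_1r$ with $r=f-b\psi$, then $\psi=G_bf$ and $\phi=Kf$. Clearly $K\le G$ and $|K|\le C(1+t)G$. We first locate the negative part of $K$. Let $\gamma:=\frac1{4\Lambda}$.

\begin{lemma}\label{L.K}
There are $c_1\in(0,1)$ and $C_1$ such that for each $\alpha_0\ge0$ and all small enough $\kappa\ge0$ (depending also on $\alpha_0$), we have $K+J\ge c_1\kappa G$, where
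\[
J(z,z'):=C_1\kappa(1+\alpha(z))^2\,\chi_{\{\alpha(z)>\alpha_0\}}\,\chi_{\{|x-x'|\le\gamma(t-t')\}}\,G(z-z').
\]
\end{lemma}

\begin{proof}
Fix $z=(t,x)$, let $\alpha:=\alpha(z)$, and use the backward coordinates $(\sigma,y):=z-z'$. We regard $b$ and $k:=K(z,z')$ as functions of $(\sigma,y)$. Let $\mathcal G$ be the solution operator of $\partial_\sigma-\Delta+b$ with zero initial data. Then $k=G-\mathcal G(bG)$, so
\begin{equation}\label{3.2}
(\partial_\sigma-\Delta+b)k=\kappa\Delta G=\kappa qG,\qquad q:=\frac{|y|^2}{4L^2\sigma^2}-\frac d{2L\sigma}.
\end{equation}

Let $I=I(\sigma,y)$ be the larger of the values of $\mathbf E\int_0^\sigma b(s,X_s)(1+|X_s|^2/s)\,ds$ for the two bridges in \eqref{2.2}. The fundamental solution of $\partial_\sigma-\Delta+b$ with pole at the origin is $G_1-\mathcal G(bG_1)$, and it is at least $e^{-I}G_1$ by the Feynman-Kac formula and Jensen's inequality. Hence \eqref{2.1} and \eqref{2.2} give
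\[
\mathcal G(bG)\le\mathcal G(bG_1)+\kappa\,\mathcal G\big(b\tfrac{|y|^2}\sigma G\big)\le(1-e^{-I})L^{d/2}G+\kappa L^{d/2}IG,
\]
and therefore
\begin{equation}\label{3.3}
k\ge\big(e^{-I}-C\kappa(1+I)\big)G.
\end{equation}

Suppose first that $|y|\le\gamma\sigma$. If $b(s,X_s)\ne0$, then $t-s\ge\tau(x)-\Lambda|X_s|$, so $s\le\alpha+\frac s4+\Lambda|\beta_s|$. For $s\ge4\alpha$ this event has probability at most $Ce^{-cs}$, and thus $I\le C(1+\alpha)^2$. Now \eqref{3.3} yields $k\ge-C\kappa(1+\alpha)^2G$. It also yields $k\ge\kappa G$ if $\alpha\le\alpha_0$ and $\kappa$ is small. This proves the claim for $|y|\le\gamma\sigma$, with any $c_1<1$.

For the remaining points let $c_1:=\gamma^2/(400M)$ and $v:=k-2c_1\kappa G$. By \eqref{3.2},
\[
(\partial_\sigma-\Delta+b)v=\kappa\big[(1-2c_1\kappa)q-2c_1b\big]G.
\]
If $\sigma_1\ge1$ is large, then $q\ge\gamma^2/100$ wherever $|y|\ge\frac\gamma2\max\{\sigma,\sigma_1\}$, so the right-hand side is non-negative there. It is at least $-C\kappa G$ for all $\sigma\ge1$. Since always $I\le C(\sigma+|y|^2)$, \eqref{3.3} shows for small $\kappa$ that $v\ge0$ when $\sigma\le\sigma_1$ and $|y|\le\gamma\sigma_1$. The maximum principle in $\{|y|>\gamma\sigma_1\}$ then gives $v\ge0$ for all $\sigma\le\sigma_1$. For $\sigma>\sigma_1$ and $|y|\ge\gamma\sigma$, Duhamel's formula and \eqref{2.2} now yield
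\[
v\ge-C\kappa G\int_{\sigma_1}^\sigma\mathbf P\big(|X_s|\le\tfrac{\gamma s}2\big)\,ds\ge-C\kappa e^{-c\sigma_1}G,
\]
with $c,C$ independent of $\sigma_1$. We fix $\sigma_1$ so that $Ce^{-c\sigma_1}\le c_1$, and obtain $k\ge c_1\kappa G$.
\end{proof}

The kernel $J$ lives at large ages, where $a$ is small. Its feedback is therefore weaker than the lower bound in Lemma \ref{L.K}.

\begin{lemma}\label{L.J}
One can choose $\alpha_0\ge\Lambda$, depending only on $d,M,\Lambda$, so that $GaJ\le\frac12c_1\kappa G$.
\end{lemma}

\begin{proof}
Let $(\sigma,y):=z-z'$ and $h(r):=M\Lambda e^{-r/\Lambda}(1+r)^2\chi_{\{r>\alpha_0\}}$. By \eqref{2.2},
\[
GaJ(z,z')\le C_1\kappa\,G(\sigma,y)\,\mathbf E\int_0^\sigma h\big(\alpha(t'+s,x'+X_s)\big)\chi_{\{|X_s|\le\gamma s\}}\,ds.
\]
If $|y|\ge2\gamma\sigma$, then $\mathbf P(|X_s|\le\gamma s)\le Ce^{-cs}$, and the expectation is at most $C\sup h$.

If $|y|\le2\gamma\sigma$, consider the times $s$ at which $\alpha(t'+s,x'+X_s)\in[j,j+1]$, for some $j\ge1$. Any two of them satisfy $|s-s'|\le1+\Lambda|X_s-X_{s'}|$, and so
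\[
|s-s'|\le2+2\Lambda|\beta_s-\beta_{s'}|.
\]
If $\beta$ were a Brownian motion, the strong Markov property at the first such time would bound their expected measure by a constant. The same then holds for the bridge, because on each half of $[0,\sigma]$ its law has density at most $2^{d/2}$ with respect to that of a Brownian motion (run backward on the second half). So the expectation is at most $C\sum_{j\ge1}\sup_{[j,j+1]}h$. Both bounds tend to $0$ as $\alpha_0\to\infty$.
\end{proof}

We fix this $\alpha_0$ and take $\kappa$ as in Lemma \ref{L.K}. Since $K\le G$, the kernel $P:=K+J-KaJ$ satisfies
\begin{equation}\label{3.4}
\tfrac12c_1\kappa G\le P\le C(1+t)^2G.
\end{equation}
Suppose now that $\phi=f+K(\mu+a\phi)$ for a bounded function $f$ and a source $\mu$. If $\rho$ solves $\rho=\mu+a\phi+aJ\rho$, then substitution gives
\begin{equation}\label{3.5}
\phi=f+(P-J)\rho\qquad\text{and}\qquad\rho=\mu+af+aP\rho.
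\end{equation}
So if $f,\mu\ge0$, then $\rho\ge0$, and hence $\phi\ge0$ wherever $\alpha\le\alpha_0$.

\begin{proof}[Proof of Theorem \ref{T.comp}]
Let $\phi:=u_1-u_2$, $\psi:=Y_2-Y_1$, $b_i:=g_i(t,x,u_i)$, and $r:=Y_1b_1-Y_2b_2$. Then $\phi_t-L\Delta\phi=\psi_t-\Delta\psi=r$, and
\[
r=Y_i(b_1-b_2)-b_{3-i}\,\psi\qquad\text{for both }i=1,2.
\]
Let $(u_j,Y_j)$ be the regular solution. We take $i=j$ where $t\ge\tau(x)$, and $i=3-j$ elsewhere. Note that $b_1-b_2$ is the sum of $g_1(\cdot,u_1)-g_2(\cdot,u_1)\ge0$ and the product of $\phi$ with a function with values in $[0,M]$. Therefore $r=\mu_1+a\phi-b\psi$ for $t<t_*$, where $\mu_1\ge0$ and $a,b$ satisfy \eqref{3.1}.

The initial values satisfy $\phi_0\ge\psi_0^+$ by hypothesis. Solving for $\psi$ gives $\phi=f+K(\mu+a\phi)$ with
\[
\mu:=\mu_1+\psi_0^+\delta_0\ge0\qquad\text{and}\qquad f:=G\big((\phi_0-\psi_0^+)\delta_0\big)+GbG_b(\psi_0^-\delta_0)\ge0.
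\]
The claim follows from \eqref{3.5} and $\alpha_0\ge\Lambda$.
\end{proof}

\section{Flames Started by Sparks}\label{S4}

In this section and the next, $d\le3$ and $g=g(x,u)$ satisfies \textbf{(H1)}. Fix a smooth convex $\Gamma$ with $0\le\Gamma'\le1$ such that $\Gamma(s)\ge\max\{s,\frac1{2M}\}$, and $\Gamma(s)=s$ for $s\ge\frac1M$. For $S\subseteq\R^d$ let $\hat S:=B_{R_1}(S)$, and
\[
g_S:=\Gamma(g)\ \text{ on }\hat S,\qquad g_S:=g\ \text{ elsewhere}.
\]
So $g_S$ increases with $S$, and $g_S=g$ for $u\ge1-\theta$. For $S\ne\emptyset$, let $(u_S,Y_S)$ be the solution with rate $g_S$ and initial data $(0,1)$. Let $H_S$ be its function from Lemma \ref{L.hot}, so that $H_S\le R_1$ on $S$ and $H_S\le C$ on $\hat S$. We define the \emph{arrival time}
\[
T_S(x):=\inf\{t\ge0\,|\,u_S(t,x)\ge\tfrac\theta2\}\ \text{ for }x\notin\hat S,\qquad T_S:=0\ \text{ on }\hat S.
\]
There is no reaction at $x$ before the time $T_S(x)$, and $T_S\le H_S$ by \eqref{2.3}. We can \emph{delay} this solution by $h>0$, letting it be $(0,1)$, with rate $g$, before the time $h$.

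The next result extends the width bound of Zlato\v s \cite{Z} to \eqref{1.1}. As in that work, the dimension enters through the divergence of $\sum_rr^{2-d}$.

\begin{proposition}\label{P.width}
There is $W=W(d,M,\theta)$ such that $H_S\le T_S+W$ for all $S$, provided $L$ is close enough to $1$.
\end{proposition}

\begin{proof}
We drop the index $S$. Let $W$ be large, and define
\begin{equation}\label{4.1}
\tau(x):=\inf_y\big\{(H(y)-W)_++C_0|x-y|\big\}.
\end{equation}
This function is $C_0$-Lipschitz, and $H-W-C_0\le\tau\le(H-W)_+$. Assume that the claim fails, and let $t_*:=\inf\{T(y)\,|\,H(y)>T(y)+W\}$. Then $\tau(x)\le T(x)$ whenever $T(x)<t_*$. This and Lemma \ref{L.hot}(i) show that the solution is $\Lambda$-regular on $[0,t_*)$, for some $\Lambda=\Lambda(W)\ge W+C_0$. Its delay by $h$ is then regular on $[0,t_*+h)$, and Theorem \ref{T.comp} gives for $L\le L_1$,
\begin{equation}\label{4.2}
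u(s+h,x)\ge u(s,x)\qquad\text{whenever }h>0,\ s<t_*,\text{ and }s\le H(x).
\end{equation}

Below we will pick $\zeta\in(0,1)$ and $R\ge1$, independently of $W$. Take $y$ with $H(y)>T(y)+W$ and $t:=T(y)<t_*+\zeta$. If $T(x)<t_*$, then $T(x)\ge H(x)-W$. So for all $x$ we have
\begin{equation}\label{4.3}
T(x)\ge t-C_0(1+|x-y|).
\end{equation}
On $B:=B_{2\sqrt W}(y)$ we have $H>t+\frac W2$. Hence $B$ does not meet $\hat S$, and the parabolic Harnack inequality gives $Y\ge c$ on $[t+2,t+\frac W2]\times B$. Let
\[
U:=\{x\in B\,|\,g(x,u(s,x))\ge\zeta\text{ for some }s<t_*\}.
\]
By \eqref{4.2}, we have $w\ge c\zeta$ on $[t+2,t+\frac W2]\times U$. Since $d\le3$, it follows that
\begin{equation}\label{4.4}
1\ge Z(t+\tfrac W2,y)\ge c\zeta\int_U\int_0^{W/4}G_1(\sigma,x-y)\,d\sigma dx\ge c\zeta\int_U\frac{dx}{1+|x-y|}.
\end{equation}
We will show that the last integral is large.

For integers $r\ge0$ let $t_r:=\inf_{|x-y|\le r}T(x)$ and $f(r):=t_r+2C_0r$. Call $r$ a \emph{record} if $f(r')\ge f(r)$ for all $r'\ge r$. The function $\min_{r'\ge r}f(r')$ increases from $r$ to $r+1$ only when $r$ is a record, and then by at most $2C_0$. It is at most $t$ at $r=0$, and at least $t+C_0(n-1)$ at $r=n$ by \eqref{4.3}. So there are at least $\frac{n-1}2$ records in $[0,n)$.

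Let $r\le\sqrt W$ be a record. Since $T$ is lower semicontinuous on $B$, there is $x$ with $|x-y|\le r$ and $T(x)=t_r$. If $w(t_r-\sigma,x')>0$ for some $\sigma>0$, then $T(x')\le t_r-\sigma$. This forces $|x'-y|>r$, and the record property gives $\sigma\le2C_0(1+|x-x'|)$. Thus
\[
\frac\theta2=u(t_r,x)=\int_{\sigma\le2C_0(1+|\xi|)}G(\sigma,\xi)\,w(t_r-\sigma,x-\xi)\,d\sigma d\xi.
\]
The function $G$ is integrable over this region and $w\le M$. We can therefore pick $\zeta$ and $R$ so that the parts where $w\le\zeta$, or $\sigma\le\zeta$, or $|\xi|\ge R$ together contribute at most $\frac\theta4$. On the rest, $G$ is bounded and $t_r-\sigma<t_*$. Hence $U\cap\{r<|\cdot-y|\le r+R\}$ has measure at least $c$. Summing over the records $r\le\sqrt W$ shows that the last integral in \eqref{4.4} is at least $c\ln W-C$. This is a contradiction for large $W$.
\end{proof}

So all the solutions $(u_S,Y_S)$ are $\Lambda$-regular on $[0,\infty)$, with $\tau_S$ from \eqref{4.1} satisfying $T_S-C\le\tau_S\le T_S$. We will increase $\Lambda$ twice more, in Lemmas \ref{L.tri} and \ref{L.free}, by amounts that depend only on $d,M,\theta$. The number $L_0$ in Theorem \ref{T.hom} is chosen for the final $\Lambda$.

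Lemma \ref{L.hot}, and Lemma \ref{L.fs} with $(0,1)$ as the second solution, now give
\begin{equation}\label{4.5}
|T_S(x)-T_S(y)|\le C(1+|x-y|),\qquad c\,d(x,S)-C\le T_S(x)\le C(1+d(x,S)).
\end{equation}
Let $t<T_S(x)$. If $w(s,y)>0$ for some $s\le t$, then $T_S(y)\le s$, and so $t-s\le C(1+|x-y|)$. Integrating $G$ over such $(s,y)$ yields
\begin{equation}\label{4.6}
u_S(t,x)\le Ce^{-c\,d(x,\{T_S\le t\})}\le Ce^{-c(T_S(x)-t)}\qquad\text{for }t<T_S(x).
\end{equation}
Arrival times are also local. There is $C_2\ge2$ such that for $N\ge2$,
\begin{equation}\label{4.7}
|T_S(x)-T_{S'}(x)|\le C\quad\text{if }d(x,S)\le N\text{ and }S\cap B_{C_2N}(x)=S'\cap B_{C_2N}(x).
\end{equation}
Indeed, $u_S(\cdot,x)\ge1-\theta$ at the time $T_S(x)+C\le CN$. At that time Lemma \ref{L.fs} gives $|u_S-u_{S'}|\le\frac\theta8$ if $C_2$ is large, and the roles of $S$ and $S'$ can be exchanged.

\begin{lemma}\label{L.tri}
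If an adiabatic solution has rate $g_{S'}$ (possibly with $S'=\emptyset$) and satisfies $H\le t_0$ on $S$, then $H\le t_0+T_S+C$ on $\R^d$. In particular,
\begin{equation}\label{4.8}
T_{S'}\le\sup_ST_{S'}+T_S+C,\qquad\text{and}\qquad T_{S'}\le T_S+C(1+r)\ \text{ if }S\subseteq B_r(S').
\end{equation}
\end{lemma}

\begin{proof}
After the time $t_1:=t_0+C$ we have $u\ge1-\theta$ on $\hat S$. The solution is therefore unchanged if its rate is switched to $g_{S'\cup S}$ at that time. Comparing it to $(u_S,Y_S)$ delayed by $t_1$ gives $u(t_1+s,x)\ge u_S(s,x)$ for $s\le\tau_S(x)+\Lambda$. For any $y$ we have $u_S\ge1-\theta$ on $[s_0,s_0+R_1]\times B_{R_1}(y)$, where $s_0:=T_S(y)+C$. If $\Lambda$ is large, then $s\le\tau_S(x)+\Lambda$ on this cylinder, and Lemma \ref{L.hot}(ii) finishes the proof.
\end{proof}

\section{Stability and Restarting}\label{S5}

From now on $L\in(1,L_0]$ is fixed. The first inequality in \eqref{4.8} needs a converse, which says that the heat left behind by a flame does not speed it up later. We deduce it from the following polynomial bound on the linearized system, proved in Appendix B.

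\begin{lemma}\label{L.lin}
Let $a:=Y_S\,\partial_ug_S(x,u_S)$ and $b:=g_S(x,u_S)$, and let $N\ge2$. If $\phi=Gr$ and $\psi=G_1r$, where $r=q+a\phi-b\psi$ on an interval $[0,t]\subseteq[0,N]$, then $|\phi|+|\psi|\le N^C\|q\|_\infty$ on that interval.
\end{lemma}

\begin{lemma}\label{L.forget}
There is $C_3$ such that the following holds for $N\ge2$, $R:=C_3\ln N$, $D\ne\emptyset$, and $S:=B_R(D)$. Let $\tilde g$ satisfy \textbf{(H1)} and equal $g$ for $x\notin D$. Consider an adiabatic solution whose rate is $\tilde g_S$ after some time $t_0\le N$, and let $(\tilde u,\tilde Y)(t)$ be its value at the time $t_0+t$. If $\tilde u(0,\cdot)\le e^{-R}$ and $1-\tilde Y(0,\cdot)\le e^{-R}$ outside $D$, then
\[
|\tilde u(t,x)-u_S(t,x)|\le\frac\theta{8N}\qquad\text{whenever }0\le t\le N\text{ and }t<T_S(x).
\]
\end{lemma}

\begin{proof}
Let $\phi:=\tilde u-u_S$ and $\psi:=Y_S-\tilde Y$. We write $\eta$ for any quantity of the form $N^Ce^{-cR}$, with $c,C$ independent of $C_3$. By Lemma \ref{L.fs} and \eqref{2.3}, there is $t_1=cR$ such that $|\phi|+|\psi|\le\eta$ outside $S$ for $t\le t_1$. So we may assume $t_1<N$. By Lemma \ref{L.hot}, there is $c_2>0$ such that
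\[
Y_S,\tilde Y\le\eta\qquad\text{on }Q:=\{(t,x)\,|\,t\ge t_1\text{ and }d(x,S)\le c_2t\}.
\]
In particular, $|\psi|\le\eta$ and $|\phi|\le\eta+CN\chi_S$ at the time $t_1$. Let $\phi^0$ and $\psi^0$ be the evolutions of $\phi(t_1,\cdot)$ and $\psi(t_1,\cdot)$ by the heat equations with diffusivities $L$ and $1$. Then $|\psi^0|\le\eta$ everywhere, and $|\phi^0|\le\eta+CNe^{-ct}\le\eta$ outside $Q$.

For $t\ge t_1$ let $\phi^1:=\phi-\phi^0$ and $\psi^1:=\psi-\psi^0$, and let $r$ be the difference of the two reaction terms. Extend these three functions by $0$ to $t<t_1$, so that $\phi^1=Gr$ and $\psi^1=G_1r$. Let $q:=r-a\phi^1+b\psi^1$, with $a,b$ from Lemma \ref{L.lin}, and let $m(t)$ be the supremum of $|\phi^1|+|\psi^1|$ up to the time $t$.

Assume that $m(t)\le1$. On $Q$, each of $r$, $a$, and $\psi^1$ is bounded by $\eta$, so $|q|\le\eta$. Outside $Q$ the two rates coincide, and Taylor's formula gives $|q|\le\eta+Cm(t)^2$. Thus Lemma \ref{L.lin} yields $m\le N^C(\eta+m^2)$. Since $m$ is continuous and $m(t_1)=0$, we obtain $m(N)\le\eta$ if $C_3$ is large. Hence $|\phi|\le\eta$ outside $Q$ for $t\in[t_1,N]$. Finally, $t\ge T_S(x)$ on $Q$ by \eqref{2.3}, and $\eta\le\frac\theta{8N}$ for large $C_3$.
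\end{proof}

\begin{proposition}\label{P.restart}
Let $\tilde g$ satisfy \textbf{(H1)}, and denote its arrival times by $\tilde T$. Let $N\ge2$ and $t\in[0,N]$. If $\{\tilde T_{S_0}\le t\}\subseteq S'$ and $\tilde g=g$ outside $S'$, then
\[
\tilde T_{S_0}(x)\ge t+T_{S'}(x)-C\ln N\qquad\text{whenever }x\notin S'\text{ and }d(x,S')\le N.
\]
\end{proposition}

\begin{proof}
We use Lemma \ref{L.forget} with $CN$ in place of $N$, and with $D:=B_{CR}(S')$ and $S:=B_R(D)$. Take the solution that defines $\tilde T_{S_0}$, and switch its rate at the time $t$ from $\tilde g_{S_0}$ to $\tilde g_S\ge\tilde g_{S_0}$. The hypotheses of the lemma hold with $t_0=t$, by \eqref{4.6} and \eqref{2.3}.

Let $s:=\tilde T_{S_0}(x)-t>0$. Comparing the switched solution to the original one gives $\tilde u(s,x)\ge\frac\theta2$. If $s<T_S(x)$, then $s\le CN$, and the lemma gives $u_S(s,x)\ge\frac\theta4$. So in any case $s\ge T_S(x)-C$ by \eqref{4.6}. It remains to note that $T_S\ge T_{S'}-CR$ by \eqref{4.8}.
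\end{proof}

\section{Fluctuations and Deterministic Flame Speeds}\label{S6}

We now assume \textbf{(H1)--(H3)}. The two proofs in this section follow the scheme of \cite{AC,ZZ}, with \eqref{4.8} and Proposition \ref{P.restart} in place of the scalar comparison principle.

\begin{proposition}\label{P.fluct}
If $S$ is deterministic, $N\ge2$, and $d(x,S)\le N$, then for all $\lambda>0$,
\[
\mathbb P\big(|T_S(x)-\E T_S(x)|\ge\lambda\big)\le C\exp\Big(-\frac{c\lambda^2}{N\ln^2N}\Big).
\]
\end{proposition}

\begin{proof}
By \eqref{4.7} and \eqref{4.8}, we may assume that $S$ is a finite subset of $\Z^d$. For integers $k\ge0$, let $S_k$ be the union of $S$ and the set of $y\in\Z^d$ such that $u_S\ge\frac\theta2$ somewhere in $[0,k]\times(y+[-\frac12,\frac12]^d)$. These sets are finite and increasing, and
\[
\{T_S\le k\}\subseteq\hat S_k\subseteq\{T_S\le k+C\}.
\]
Let $k_*$ be the first $k$ with $x\in\hat S_k$. Then $|T_S(x)-k_*|\le C$ and $k_*\le CN$. For $k<k_*$, \eqref{4.8} and Proposition \ref{P.restart} give
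\begin{equation}\label{6.1}
|T_S(x)-k-T_{S_k}(x)|\le C\ln N.
\end{equation}
Applying that proposition at any $y\in S_{k+1}\setminus\hat S_k$ gives $T_{S_k}(y)\le C\ln N$. So by \eqref{4.5},
\begin{equation}\label{6.2}
S_k\subseteq S_{k+1}\subseteq B_{C\ln N}(S_k).
\end{equation}

Let $\mathcal F_k$ be the $\sigma$-algebra generated by $S_1,\dots,S_k$. Consider its atom $E=\{S_1=D_1,\dots,S_k=D_k\}$, and let $D:=D_k$. Let $u'$ be defined as $u_S$, but with the rate $g_S\chi_{\hat D}$. If one of $u_S$ and $u'$ stays below $\frac\theta2$ outside $\hat D$ up to the time $k$, then the two coincide until then, by uniqueness. Hence $E$ is also the corresponding event for $u'$, and so $E\in\mathcal E(\hat D)$.

Next, replace $g$ on $B_{R_1+r_0}(D)$ by a fixed function that satisfies \textbf{(H1)}, and let $\tilde T_D$ be the resulting arrival time. It is independent of $\mathcal E(\hat D)$. Proposition \ref{P.restart} with $t=0$ and $S'=B_{R_1+r_0}(D)$, used in both directions, gives $|\tilde T_D(x)-T_D(x)|\le C\ln N$. (If $x\in S'$, both terms are bounded.)

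Let $\nu(D):=\E T_D(x)$, and consider the martingale $\mathcal X_k:=\E[T_S(x)\,|\,\mathcal F_k]$. From \eqref{6.1} and the last two paragraphs we obtain
\[
\big|\mathcal X_k-j-\nu(S_j)\big|\le C\ln N,\qquad\text{where }j:=\min\{k,k_*\}.
\]
For $k\ge k_*$ this holds because $\nu(S_{k_*})=0$. Now \eqref{6.2} and \eqref{4.8} yield $|\mathcal X_{k+1}-\mathcal X_k|\le C\ln N$. We also have $\mathcal X_0=\E T_S(x)$, and $|\mathcal X_n-T_S(x)|\le C$ for some deterministic $n\le CN$. Azuma's inequality finishes the proof.
\end{proof}

For $e\in\mathbb S^{d-1}$ and $l\in\R$, let $\calH_{e,l}:=\{y\,|\,y\cdot e\le l\}$.

\begin{proposition}\label{P.speed}
There is a Lipschitz $c^*:\mathbb S^{d-1}\to(0,\infty)$ such that almost surely, for all large enough $N$, all $e\in\mathbb S^{d-1}$, and all $|x|,|l|\le N$, we have
\[
\Big|T_{\calH_{e,l}}(x)-\frac{(x\cdot e-l)_+}{c^*(e)}\Big|\le C\sqrt N\ln^2N.
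\]
\end{proposition}

\begin{proof}
Fix $e$, and let $\calH_l:=\calH_{e,l}$ and $m(l):=\E T_{\calH_{-l}}(0)$. Stationarity, \eqref{4.5}, and \eqref{4.8} give
\[
|\E T_{\calH_l}(x)-m(x\cdot e-l)|\le C,\qquad\text{and}\qquad m(l)\le m(l')+C\ \text{ for }l\le l'.
\]
Let $l,l'\in(0,N]$, $x:=(l+l')e$, $B:=B_{C_2N}(x)$, and $\sigma_N:=\sqrt N\ln^2N$. We use Proposition \ref{P.fluct} at the lattice points of $B$, and then \eqref{4.5}. It follows that with positive probability,
\[
|T_{\calH_0}(y)-m(y\cdot e)|\le C\sigma_N\ \text{ for all }y\in B,\qquad\text{and}\qquad|T_{\calH_l}(x)-m(l')|\le C\sigma_N.
\]
Fix such an $\omega$. Then \eqref{4.8} with $S=\calH_l\cap B$, together with \eqref{4.7}, gives $m(l+l')\le m(l)+m(l')+C\sigma_N$. On the other hand, for $t:=m(l)-C\sigma_N$ we have $\{T_{\calH_0}\le t\}\subseteq\calH_l\cup(\R^d\setminus B)$. If $t\ge0$, then Proposition \ref{P.restart} and \eqref{4.7} give $m(l+l')\ge t+m(l')-C\sigma_N$, and this is obvious if $t<0$. Hence
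\[
|m(l+l')-m(l)-m(l')|\le C\sigma_N.
\]
Therefore $\bar m(l):=\lim_{k\to\infty}2^{-k}m(2^kl)$ exists and is additive, and $|\bar m(l)-m(l)|\le C\sigma_N$ for $l\in(0,N]$. It lies between $cl$ and $Cl$ by \eqref{4.5}, so it has the form $l/c^*(e)$.

Finally, \eqref{4.7} and \eqref{4.8} show that for $|x|,|l|,|l'|\le N$,
\[
|T_{\calH_{e,l}}(x)-T_{\calH_{e',l'}}(x)|\le C(1+N|e-e'|+|l-l'|).
\]
Thus $c^*$ is Lipschitz. It also suffices to verify the claim on a net of $N^C$ triples $(e,l,x)$ for each integer $N$, which follows from Proposition \ref{P.fluct} and the Borel-Cantelli lemma.
\end{proof}

\section{Proofs of Theorems \ref{T.hom} and \ref{T.wulff}}\label{S7}

We first trap general solutions, which need not be regular, between sparked ones.

\begin{lemma}\label{L.free}
Let $(u,Y)$ solve \eqref{1.1} with $(1-\frac\theta4)\chi_{B_{R_0}(S_-)}\le u(0,\cdot)=1-Y(0,\cdot)\le\chi_D$. Let $N\ge2$ and $S_+:=B_{C_3\ln N}(D)$. Then $Y(t,x)\le Ce^{-c(t-T_{S_-}(x))}$, and
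\[
u(t,x)\le Ce^{-c(T_{S_+}(x)-t)}+N^{-1}\qquad\text{for }t<\min\{T_{S_+}(x),N\}.
\]
\end{lemma}

\begin{proof}
The first claim follows from Lemmas \ref{L.tri} and \ref{L.hot}, because $H=0$ on $S_-$. Let $(\tilde u,\tilde Y)$ be the solution with the same initial data and with rate $g_{S_+}$. By Lemma \ref{L.forget}, we have $\tilde u\le u_{S_+}+\frac\theta{8N}<\theta$ for $t<\min\{T_{S_+}(x),N\}$. By Lemma \ref{L.tri}, its function $H$ is at most $T_{S_+}+C$, with $C=C(d,M,\theta)$. So if $\Lambda$ is large, this solution is $\Lambda$-regular on $[0,N)$ with $\tau_{S_+}$. Theorem \ref{T.comp} now gives $u\le\tilde u$ at the points in question, and \eqref{4.6} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.hom}]
Fix $\omega$ for which Proposition \ref{P.speed} holds.

\emph{Step 1: arrival times.} Let $S_\eps$ be sets with $d(\cdot,\eps S_\eps)\to d(\cdot,A)$ locally uniformly, and let $V_\eps(x):=\eps T_{S_\eps}(x/\eps)$. By \eqref{4.5}, each sequence $\eps\to0$ has a subsequence along which $V_\eps$ converges locally uniformly to a Lipschitz $V$ with $c\,d(\cdot,A)\le V\le Cd(\cdot,A)$. We show that $V$ solves \eqref{1.3}, as is done for monotone schemes in \cite{BS}. By uniqueness, the whole family then converges.

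Let $x_0\notin\bar A$ and $p=|p|e$, with $e\in\mathbb S^{d-1}$. For small $l>0$ let $B:=B_{C_2l}(x_0)$ and $\Pi:=\{x\,|\,(x-x_0)\cdot e\le-l\}$.

Suppose that $V(x)\le V(x_0)+p\cdot(x-x_0)+o(|x-x_0|)$. Then $V\le V(x_0)-|p|l+o(l)$ on $\Pi\cap B$. We apply \eqref{4.8} with $S=\eps^{-1}(\Pi\cap B)$, and then \eqref{4.7} and Proposition \ref{P.speed}. This gives
\[
V(x_0)\le V(x_0)-|p|l+o(l)+l/c^*(e),
\]
so $c^*(e)|p|\le1$.

Suppose instead that $V(x)\ge V(x_0)+p\cdot(x-x_0)-o(|x-x_0|)$. Then there is a positive $t=V(x_0)-|p|l-o(l)$ such that $\{V_\eps\le t\}\subseteq\Pi\cup(\R^d\setminus B)$ for all small $\eps$ in our subsequence. Proposition \ref{P.restart} with $N=C'/\eps$ for a large fixed $C'$, together with \eqref{4.7} and Proposition \ref{P.speed}, gives $V(x_0)\ge t+l/c^*(e)$. So $c^*(e)|p|\ge1$.

\emph{Step 2: the fuel and the fresh region.} We use Lemma \ref{L.free} with $N=\eps^{-2}$, $\eps D=B_{r_\eps}(A)$, and $\eps S_-=\{x\,|\,B_{r_\eps+\eps R_0}(x)\subseteq A\}$. Step 1 applies to both $S_-$ and $S_+$. Hence $Y_\eps$ is exponentially small in $\eps^{-1}$ on compact subsets of $\{t>V(x)\}$, and $u_\eps\to0$ locally uniformly on $\{t<V(x)\}$. By \eqref{2.3}, also $Z_\eps:=1-Y_\eps\to0$ there.

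\emph{Step 3: the burnt temperature.} Let $(t_\eps,x_\eps)\to(t,x)$ with $t>V(x)$, and fix $\sigma\in(0,t-V(x))$. We apply Duhamel's formula from the (rescaled) time $t_\eps-\sigma$. By Step 2, the reaction after that time contributes $o(1)$ to $u_\eps(t_\eps,x_\eps)$, and the heat evolution of $Z_\eps(t_\eps-\sigma,\cdot)$ contributes $1+o(1)$. The difference $u-Z$ vanishes initially and solves $(\partial_t-L\Delta)(u-Z)=\kappa\Delta Z$. So the remaining contribution is
\[
\kappa\int_0^{t_\eps-\sigma}\frac{ds}{t_\eps-s}\int_{\R^d}\Delta G(1,\xi)\,Z_\eps\big(s,x_\eps-\sqrt{\eps(t_\eps-s)}\,\xi\big)\,d\xi.
\]
The inner integral is bounded. It tends to $0$ for each $s\ne V(x)$, by Step 2 and because $\int\Delta G(1,\xi)\,d\xi=0$. Thus $u_\eps(t_\eps,x_\eps)\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.wulff}]
By \eqref{4.8}, the process $T_{\{y\}}(x)+C$ is subadditive. By \eqref{4.5} and \eqref{4.8}, it is Lipschitz in both variables and comparable to $|x-y|$, up to additive constants. Kingman's theorem \cite{Ki} therefore gives an almost sure limit of $\frac1nT_{\{0\}}(nx)$ for each $x\in\Z^d$. This limit is invariant under translations of the medium, and hence deterministic. The Lipschitz bounds extend this to locally uniform convergence of $\eps T_{\{0\}}(\cdot/\eps)$ to a convex, positively homogeneous $V$ with $c|x|\le V(x)\le C|x|$. Let $\mathcal S:=\{V<1\}$. In Lemma \ref{L.free} we can take bounded $S_-$ and $D$, and then $T_{S_\pm}=T_{\{0\}}+O(\ln N)$ by \eqref{4.8}. Steps 2 and 3 above now apply without change.
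\end{proof}

\appendix

\section{Proofs of Lemmas \ref{L.hot} and \ref{L.fs}}

By \eqref{2.3}, we have $u\ge1-\theta$ wherever $Z\ge1-\frac\theta2$. So $Z_t-\Delta Z\ge f_0(Z)$ for a fixed Lipschitz $f_0$ that vanishes on $[0,1-\frac\theta2]\cup\{1\}$ and is positive on $(1-\frac\theta2,1)$. By \cite{AW}, there are $R_0,c_0>0$ such that the solution to $v_t=\Delta v+f_0(v)$ with initial datum $(1-\frac\theta4)\chi_{B_{R_0}(0)}$ converges to $1$ uniformly on $B_{c_0t}(0)$. Hence, if $Y(t_0,\cdot)\le\frac\theta4$ on $B_{R_0}(y)$, then $Y_t\le\Delta Y-\frac1MY$ on the set where $t\ge t_0+C$ and $|x-y|\le c_0(t-t_0)$. For small $\lambda>0$ and large $C'$, the function
\[
C'\exp\Big(\lambda\big(\sqrt{1+|x-y|^2}-c_0(t-t_0)\big)\Big)
\]
is a supersolution on this set and is at least $1$ outside it. So it dominates $Y$, which proves Lemma \ref{L.hot}(i). In (ii), the Feynman-Kac formula gives $Y(s+R_1,\cdot)\le e^{-R_1/2M}+Ce^{-cR_1}$ on $B_{R_0}(y)$ for large $R_1$, which suffices.

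For Lemma \ref{L.fs} we may assume $\eta>0$. The weight $m(x):=\eta+\eta'e^{-d(x,D)}$ satisfies $G(t,\cdot)*m\le Ce^{Ct}m$, and the same holds for $G_1$. The two reaction terms differ by at most $M(|u_1-u_2|+|Y_1-Y_2|+m)$. The claim follows from Duhamel's formula and Gr\"onwall's inequality, applied to the supremum of $(|u_1-u_2|+|Y_1-Y_2|)/m$.

\section{Proof of Lemma \ref{L.lin}}

The functions $a,b$ satisfy \eqref{3.1} with $\tau=\tau_S$, so we can use $K,J,P$ from Section \ref{S3}. We work on $[0,N]$, where these kernels are bounded by $N^CG$. The idea is to build a supersolution from $v:=\partial_tu_S$.

Differentiating the system in time gives $w_t=av-bZ_t$ and $v=K(\mu+av)$, where $\mu:=g_S(\cdot,0)\delta_0\ge0$. For $t\ge h>0$ we also have
\[
v(t)=G(h)*w(t-h)+\int_0^{t-h}\partial_tG(t-s)*w(s)\,ds+\int_{t-h}^tG(t-s)*w_t(s)\,ds,
\]
and similarly for $Z_t$. Since $w\le M$ and $\|\partial_tG(s)\|_1\le C/s$, a small fixed $h$ yields $|v|+|Z_t|\le C\ln N$.

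Let $\rho$ solve $\rho=\mu+av+aJ\rho$. By \eqref{3.5}, we have $\rho=\mu+aP\rho\ge0$ and $v\le P\rho$. Lemma \ref{L.J} gives $G\rho\le G\mu+G|av|+\frac12G\rho$. Hence $G\rho\le N^C$, and then also $\rho-\mu\le N^C$.

If $a(t,x)>0$, then $u_S(t,x)\ge\theta$, so
\[
\theta\le\int_0^tv(t',x)\,dt'\le N^C\int_{s<t}\rho(ds,dy)\int_0^{t-s}G(\sigma,x-y)\,d\sigma.
\]
For any $h>0$, the part with $\sigma\le h$ contributes at most $hN^C$. For $\sigma\in[h,t-s]$ we have $G(\sigma,\cdot)\le(N/h)^{d/2}G(t-s,\cdot)$. Taking $h$ to be a large negative power of $N$, we obtain
\[
\int_{s<t}(t-s)\,G(t-s,x-y)\,\rho(ds,dy)\ge N^{-C}.
\]
Now let $\bar\rho:=t\rho$, which is a function with values in $[0,N^C]$. The lower bound in \eqref{3.4} and $\kappa>0$ give
\[
(\bar\rho-aP\bar\rho)(z)=a(z)\int(t-t')P(z,z')\,\rho(dz')\ge N^{-C}a(z).
\]
Since $(I-aP)^{-1}$ preserves non-negativity, it follows that $(I-aP)^{-1}a\le N^C$.

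Finally, the function $\phi$ from the lemma satisfies $\phi=K(q+a\phi)$. By \eqref{3.5}, we have $\phi=(P-J)\rho'$, where $\rho'-q=(I-aP)^{-1}aPq$. Since $|aPq|\le N^C\|q\|_\infty a$, we obtain $|\rho'|\le N^C\|q\|_\infty$. The same bound then holds for $\phi$ and for $\psi=G_b(q+a\phi)$.

\end{document}
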